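# Fréchet–Lie groups without one-parameter subgroups, and Milnor's questions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the additive topological group $c_0$ is a Lie group modelled on $\mathbb R^{\mathbb N}$. This answers five foundational questions of Milnor in the negative, within the class of abelian Fréchet–Lie groups. We use it to determine which Lie algebra structures on $\mathbb R^{\mathbb N}$ come from Lie groups. We then construct Lie groups with no nontrivial one-parameter subgroup on the standard model spaces, including $C^\infty(S^1)$ and spaces of analytic germs, and we give a complex analytic example. As a consequence, a reflexive Fréchet space is a Banach space if and only if every Lie group modelled on it is regular.

## 1. Introduction

Lie groups are understood in Milnor's sense [M1, M2]. Model spaces are complete Hausdorff locally convex spaces, and a map is smooth if all its iterated directional derivatives exist and are jointly continuous. A Lie group is *regular* if every smooth path in its Lie algebra is the logarithmic derivative of a path starting at the identity, whose endpoint depends smoothly on the given path. A *Silva space* is a countable inductive limit of Banach spaces with compact injective linking maps. We write $\omega=\mathbb R^{\mathbb N}$, with the product topology.

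Kamran and Robart [KR] integrate the isotropy algebras of analytic Lie pseudogroups to regular Lie groups modelled on Silva spaces. There, as in most of infinite-dimensional Lie theory, the correspondence between groups and algebras rests on regularity. Milnor's questions ask how much of it follows from the definition of a Lie group alone (see [M1], [G1], [Ne]).

1. Is every Lie group regular?
2. Does every Lie group have an exponential function?
3. Are 1-connected Lie groups with isomorphic Lie algebras isomorphic?
4. Is every continuous homomorphism of Lie groups smooth?
5. Is the kernel of a smooth homomorphism a Lie subgroup, that is, a submanifold?

### Previous results

All five answers are positive for Banach–Lie groups. Question 3 has a positive answer for regular groups [M2], and Question 4 for Hölder continuous homomorphisms (Glöckner; see [G1, §6]). If incomplete model spaces are allowed, there are Lie groups without one-parameter subgroups [G2].

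Questions 1 and 2 were still open in the monograph [GN]. Han and Saluta [HS] recently answered both negatively, using Golod's nil algebras. They construct a non-regular group $H$ modelled on $\mathbb C^{(\mathbb N)}$, and show that $C^\infty(S^1,H)\rtimes\mathbb R$ has a tangent vector that generates no one-parameter subgroup. Both groups are non-metrizable and noncommutative.

To my knowledge, Questions 1 and 2 have remained open for Fréchet–Lie groups and for abelian Lie groups, and Questions 3–5 have remained open altogether. It is known that a connected abelian Lie group *with a smooth exponential function* is a quotient of its Lie algebra [MT]. A remark in [HS, §2] quotes this classification without that hypothesis. Theorem A shows that the hypothesis cannot be dropped.

### New results

**Theorem A.** *The additive topological group $c_0$ has a Lie group structure $\mathfrak c$ that is diffeomorphic to $\omega$. The inclusion $\mathfrak c\to\omega$ is smooth and induces an isomorphism of Lie algebras. Moreover:*

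1. *A vector $v\in\omega$ generates a one-parameter subgroup of $\mathfrak c$ only if $v\in c_0$. Thus $\mathfrak c$ has no exponential function and is not regular.*
2. *The contractible Lie groups $\mathfrak c$ and $\omega$ are not isomorphic.*
3. *The identity map from $\mathfrak c$ to the Banach space $c_0$ is an isomorphism of topological groups that is not smooth.*
4. *The kernel of the smooth homomorphism $\ell^2\times\mathfrak c\to\omega$, $(a,y)\mapsto(na_n-y_n)_n$, is not a submanifold.*

So all five questions have negative answers for abelian Fréchet–Lie groups. The same construction gives a complete form of Lie's third theorem on $\omega$.

**Theorem B.** *Let $\mathfrak g$ be a topological Lie algebra whose underlying space is $\omega$. The following are equivalent.*

1. *$\mathfrak g$ is the Lie algebra of a Lie group.*
2. *$\mathfrak g$ is a projective limit of finite-dimensional Lie algebras.*
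3. *$\mathfrak g$ is the Lie algebra of a 1-connected Lie group with no exponential function.*

Hofmann and Neeb [HN] proved that such a projective limit belongs to a regular Lie group, or to one with a smooth exponential function, exactly when all but finitely many of its simple Levi factors are $\mathfrak{sl}_2(\mathbb R)$. Hence $\mathfrak{su}(2)^{\mathbb N}$ is the Lie algebra of a Lie group, but of no regular one. Also, the formal isotropy algebra of every Lie pseudogroup of infinite type has at least two non-isomorphic 1-connected Lie groups.

One-parameter subgroups can be absent altogether, on a prescribed model space.

**Theorem C.** *Let $E$ be one of the following:*

- *a separable, reflexive, non-normable Fréchet space with a continuous norm;*
- *a Silva space of uncountable dimension;*
- *the space $\omega$.*

*Then the manifold $E$ carries a smooth abelian group law such that the resulting Lie group $G$ admits no nontrivial continuous homomorphism $\mathbb R\to G$, and admits a continuous homomorphism $G\to\mathbb R$ that is not smooth.*

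This covers $C^\infty(M)$ for compact $M$ of positive dimension, the Schwartz space, and spaces of analytic germs. For example, the analytic pseudogroup $(x,y)\mapsto(x,y+f(x))$ has the abelian isotropy algebra $x\,\mathbb R\{x\}\partial_y$. By Theorem C, the uniqueness in the integration theorem of [KR] fails for this algebra once regularity is dropped.

**Corollary.** *Let $E$ be a reflexive Fréchet space or a Silva space. Every Lie group modelled on $E$ is regular if and only if $E$ is normable. In the Fréchet case, "is regular" may be replaced by "has an exponential function".*

Analyticity does not restore one-parameter subgroups.

**Theorem D.** *There is an infinite-dimensional complex nuclear Fréchet space with a holomorphic abelian group law that has no nontrivial continuous one-parameter subgroup.*

The Corollary is not claimed for all non-reflexive Fréchet spaces. Its proof covers those that have no continuous norm or satisfy condition (F) of §4.1.

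## 2. The group $\mathfrak c$

We consider $\omega$, the Banach space $c_0$, and subspaces of their finite products with each other and with $\mathbb R$, all with their standard coordinates. Call a map between such spaces *finitary* if it is continuous and each of its coordinates is, near each point, a $C^\infty$ function of finitely many coordinates.

Compositions of finitary maps are finitary, and finitary maps $\omega\to\omega$ are smooth. Write $X\approx Y$ if there is a bijection that is finitary in both directions.

We shall prove that $c_0\approx\omega$. The existence of a homeomorphism is a case of the Anderson–Kadec theorem [An, Ka]. Local dependence on finitely many coordinates is familiar from smooth norms on $c_0$ [BF].

**Lemma 2.1.** $\omega\times c_0\approx\omega\times\omega$.

*Proof.* Choose a smooth even function $\theta$ that vanishes on $[-1,1]$, is nondecreasing and unbounded on $[0,\infty)$, and has $\theta(2)=1$. Put $a_{ki}(y)=i\,\theta(ky)$ and
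$$\Omega=\{(t,y)\in\omega\times\omega:\ t_k>a_{ki}(y_i)\text{ for all }1\le k\le i\}.$$
On $\Omega$ we have $t_k>0$, and $|y_i|<2/k$ whenever $i\ge\max(k,t_k)$. Hence $(t,y)\mapsto y$ is a continuous map $\Omega\to c_0$. Define
$$b_{ki}=\frac{a_{ki}(y_i)}{t_k-a_{ki}(y_i)},\qquad u_i=y_i\Big(1+\sum_{k\le i}b_{ki}\Big),\qquad s_k=\log t_k-\sum_{i\ge k}b_{ki}.$$

Fix positive $t_1,\dots,t_i$. The admissible values of $y_i$ form a bounded symmetric open interval. On it $\partial u_i/\partial y_i\ge1$, and $u_i\to\pm\infty$ at its ends. So $y_i$ is a smooth function of $(\log t_1,\dots,\log t_i,u_i)\in\mathbb R^{i+1}$. Thus $(t,y)\mapsto(\log t,u)$ gives $\Omega\approx\omega\times\omega$.

Now fix $y\in c_0$ and $k$. There is $n\geq k$ such that $a_{ki}(y_i')=0$ for all $i>n$ and all $y'$ in a norm neighbourhood of $y$. The admissible values of $t_k$ form the interval $(\max_i a_{ki}(y_i),\infty)$. On it $\partial s_k/\partial t_k>0$, and $s_k$ runs from $-\infty$ to $+\infty$. So $t_k$ is locally a smooth function of $(s_k,y_k,\dots,y_n)$. Thus $(t,y)\mapsto(s,y)$ gives $\Omega\approx\omega\times c_0$. ∎

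**Lemma 2.2.** $c_0\approx\omega\times c_0$.

*Proof.* We first construct a bijection $\Psi:c_0\to\mathbb R\times c_0$, finitary in both directions, such that $\Psi(y)=(t,z)$ implies
$$\|z\|\le2\|y\|,\qquad \|y\|\le3\max(1,\|z\|).\tag{2.1}$$

Let $\rho$ be a diffeomorphism of $\mathbb R^2$ that rotates each circle about $0$. Take the angle to be $0$ for radius $\le1/2$ and $\pi/2$ for radius $\ge1$. For $y=(y_0,y_1,\dots)\in c_0$, define recursively
$$\sigma_0=y_0,\qquad(2\sigma_n,z_n)=\rho(\sigma_{n-1},y_n)\quad(n\ge1).$$
Both $2|\sigma_n|$ and $|z_n|$ are at most $|\sigma_{n-1}|+|y_n|$. This gives $|\sigma_n|\le\|y\|$ and the first inequality in (2.1).

Either $(\sigma_{n-1},y_n)$ lies in the unit disc, or $|\sigma_{n-1}|=|z_n|$. So every $|\sigma_n|$ is at most $\max(1,\|z\|)$. Since $|y_n|\le2|\sigma_n|+|z_n|$, the second inequality follows.

On a small neighbourhood of any point of $c_0$, we have $|y_n|<1/6$ for all $n$ beyond a fixed $n_0$. Then $|\sigma_n|\le1/6+2^{n_0-n}\|y\|$. So there is $m$ such that, on this neighbourhood, $2\sigma_n=\sigma_{n-1}$ and $z_n=y_n$ for all $n>m$. Put $t=\lim2^n\sigma_n$. Then $\Psi(y)=(t,z)$ is finitary.

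Conversely, given $(t,z)$, choose $m$ with $|2^{1-n}t|<1/4$ and $|z_n|<1/4$ for $n>m$. The same $m$ works near $(t,z)$. Put $\sigma_n=2^{-n}t$ for $n\ge m$ and $y_n=z_n$ for $n>m$, and run the recursion backwards. This produces the unique preimage and shows that $\Psi^{-1}$ is finitary.

Finally, regard $c_0$ as the $c_0$-sum of countably many copies of itself. Send $(y^k)_k$ to $((t_k)_k,(z^k)_k)$, where $(t_k,kz^k)=\Psi(ky^k)$. By (2.1),
$$\|z^k\|\le2\|y^k\|,\qquad\|y^k\|\le3\max(1/k,\|z^k\|).$$
So this is a bijection $c_0\to\omega\times c_0$. Each block is finitary in both directions, and these bounds on the tails give continuity in both directions. ∎

The two lemmas give $c_0\approx\omega$. Use such a bijection as a global chart $x=(x_k)$ on $c_0$, and call the resulting manifold $\mathfrak c$. Let $y_i$ be the standard coordinates of $c_0$. Then:

- **(P1)** A map $f$ from a manifold to $\mathfrak c$ is smooth if and only if it is norm-continuous and every $y_i\circ f$ is smooth.
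- **(P2)** At every point $p$, the map $(dy_i)_i:T_p\mathfrak c\to\omega$ is a topological isomorphism.

Property (P1) follows directly from the definition of finitary maps. For (P2), the Jacobian matrices $(\partial y_i/\partial x_k)$ and $(\partial x_k/\partial y_i)$ have finitely many nonzero entries in each row, so they define continuous operators on $\omega$. By the chain rule they are mutually inverse.

*Proof of Theorem A.* By (P1), subtraction on $\mathfrak c$ is smooth. By (P2), the inclusion into $\omega$ induces an isomorphism of Lie algebras.

Every continuous homomorphism $\mathbb R\to c_0$ has the form $t\mapsto tv$ with $v\in c_0$. This proves (1), and (2) follows.

If the identity $\mathfrak c\to c_0$ were smooth, the surjection in (P2) would take its values in $c_0$. This proves (3).

For (4), suppose that the kernel $K$ is a submanifold. Then $T_0K$ is a closed subspace of
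$$\Gamma=\{(a,(na_n)_n):a\in\ell^2\}\subset\ell^2\times\omega .$$
By (P1), $T_0K$ contains the elements with $a$ finitely supported. Hence $T_0K=\Gamma\cong\ell^2$. By the Banach inverse function theorem, the projection $K\to\ell^2$ is a local diffeomorphism at $0$. Its image is then an open subgroup, hence all of $\ell^2$. But the image does not contain $(1/n)_n$. ∎

## 3. Lie's third theorem on $\omega$

We prove Theorem B. The implication (3)⇒(1) is trivial.

**(1)⇒(2).** This is the usual kind of obstruction from the adjoint representation; compare [Ne, §VI.2]. Let $\mathfrak g=\mathbf L(G)$, let $\lambda\in\mathfrak g'$, and put $f_X(g)=\lambda(\operatorname{Ad}(g)X)$. By joint continuity, $f_X(g)$ is bounded for $g$ in an open identity neighbourhood $U$ and $X$ in a zero neighbourhood. The latter contains a subspace of finite codimension, and for $X$ in that subspace $f_X$ must vanish on $U$.

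Thus $I=\{X:f_X|_U=0\}$ is a closed subspace of finite codimension contained in $\ker\lambda$. The left-invariant derivative of $f_X$ along $Y$ is $f_{[Y,X]}$, so $I$ is an ideal. Taking finite intersections, we find such an ideal inside every closed subspace of finite codimension. This gives (2).

**(2)⇒(3).** Write $\mathfrak g=\varprojlim\mathfrak g_n$, with $\mathfrak g_0=0$ and surjective bonding maps. After refining the sequence, each $\mathfrak k_n=\ker(\mathfrak g_n\to\mathfrak g_{n-1})$ is a minimal nonzero ideal, hence abelian or simple.

Let $G_n$ be the 1-connected group of $\mathfrak g_n$. The kernel $K_n$ of $G_n\to G_{n-1}$ is 1-connected, because $\pi_1$ and $\pi_2$ of $G_{n-1}$ vanish.

- If $\mathfrak k_n$ is simple, then $G_n=K_n\times G_{n-1}$ as groups.
- If $\mathfrak k_n$ is abelian, then $K_n$ is a vector group. Choose a smooth section $s$ with $s(e)=e$, and identify $K_n\times G_{n-1}$ with $G_n$ by $(a,g)\mapsto a\,s(g)$.

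In this way $G_\infty=\varprojlim G_n$ becomes $\prod K_n$. Write $g=(g_n)$.

*Choice of coordinates.* We choose recursively compact sets $C_n\subset G_{n-1}$ and smooth open embeddings $\kappa_n:\mathbb R^{d_n}\to K_n$ with $\kappa_n(0)=e$. Put $O_n(r)=\kappa_n([-r,r]^{d_n})$.

Once $\kappa_i$ is chosen, fix increasing compact sets $L_{i,n}\supset O_i(1)$, for $n>i$, whose interiors exhaust $K_i$. Let $C_n=\prod_{i<n}L_{i,n}$. We choose $\kappa_n$ so that, for $0\le k\le n$ and all $g,h\in G_\infty$ projecting into $C_n$,
$$g_n,h_n\in O_n(2^{-k-1})\quad\Longrightarrow\quad(gh^{-1})_n\in O_n(2^{-k}).\tag{3.1}$$

If $K_n$ is a vector group, choose $n+2$ strictly nested cubes from the inside outwards, using compactness. If $K_n$ is simple, choose them in a chart from the outside inwards, using continuity. In that case take the outermost cube so small that it contains no nontrivial subgroup. In both cases, a coordinatewise reparametrization gives the cubes the radii $2^{-k}$.

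*The group.* Let $H_m$ be the set of $g\in G_\infty$ such that $g_n=\kappa_n(a_n)$ for $n>m$, with $\|a_n\|_\infty\to0$. Concatenating the $a_n$ identifies $H_m$ with $G_m\times\mathfrak c$. By (P1), $H_m$ is an open submanifold of $H_{m+1}$.

Therefore $H=\bigcup H_m$ is a 1-connected manifold modelled on $\omega$. It is Hausdorff because it injects continuously into $G_\infty$. A map into $H$ is smooth exactly when it is continuous and its components in all $K_n$ are smooth.

Fix $k$ and a point of $H\times H$. For $(g,h)$ in a suitable neighbourhood, and all $n$ beyond a fixed index, $g$ and $h$ project into $C_n$ and $g_n,h_n\in O_n(2^{-k-1})$. By (3.1), $(gh^{-1})_n\in O_n(2^{-k})$ for all these $n\ge k$. Hence $H$ is a subgroup of $G_\infty$, and $(g,h)\mapsto gh^{-1}$ is continuous on $H\times H$. Its components are smooth, so $H$ is a Lie group. By (P2), the homomorphisms $H\to G_n$ induce an isomorphism $\mathbf L(H)\to\mathfrak g$.

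*No exponential function.* We construct $v\in\mathfrak g$, by successive lifts to the $\mathfrak g_n$, such that
$$\text{for each }n\text{ there is }t\in[0,1]\text{ with }(\exp tv)_n\notin O_n(1).\tag{3.2}$$
In the simple case this is possible because $O_n(1)$ contains no nontrivial subgroup. In the abelian case, adding $w\in\mathfrak k_n$ to a lift $v$ changes $(\exp tv)_n$ by $\int_0^te^{\tau\operatorname{ad}v}w\,d\tau$. For small $t>0$ this is a nonzero linear function of $w$, so a large $w$ works.

A one-parameter subgroup of $H$ with derivative $v$ would have to be $t\mapsto\exp tv$. The image of $[0,1]$ would be compact in some $H_m$. Its $n$-th components would then lie in $O_n(1)$ for all large $n$, contradicting (3.2). ∎

## 4. Groups without one-parameter subgroups

We obtain the group law as a limit of conjugates of addition. The conjugated laws converge, although the inverses of the conjugating maps do not. This is in the spirit of the Anosov–Katok method [AK].

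### 4.1. What is needed from the model space

Let $E$ be a Fréchet or Silva space. Then $E$ is complete, and a map on a finite power of $E$ is continuous as soon as it is continuous on compact sets.

A *scale* on $E$ consists of a subspace $D\subset E'$ and, for each $j\ge1$, absolutely convex sets $A_{j,1}\subset\dots\subset A_{j,j+1}$, with the following properties.

- **(S1)** Every element of $D$ is bounded on every $A_{j,\ell}$.
- **(S2)** Let $Q=\sum\mu_i\otimes e_i$ be the projection of a finite biorthogonal system with $\mu_i\in D$. For $\ell\le j$ and $\varepsilon>0$, there are $e\in\ker Q\cap\varepsilon A_{j,\ell+1}$ and $\mu\in D$ such that $\mu Q=0$, $\mu(e)=1$, and $|\mu|\le\varepsilon$ on $A_{j,\ell}$.
- **(S3)** Let $B$ be bounded and $p$ a continuous seminorm. For all large $j$, we have $B\subset jA_{j,j}$, and for each $\ell\le j$ one of two alternatives holds: either $p\le j$ on $A_{j,\ell+1}$, or $\ell\ge2$ and $B\subset jA_{j,\ell-1}$.

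For Fréchet spaces we use a condition of the type studied by Bellenot and Dubinsky [BD].

**(F)** There are seminorms $p_0\le p_1\le\cdots$ defining the topology, and a space $D$ of $p_0$-continuous functionals on which the dual norms $|\cdot|_k$ are pairwise inequivalent.

**Lemma 4.1.** *A Fréchet space satisfying (F) has a scale with that $D$. A Silva space of uncountable dimension has a scale with $D=E'$.*

*Proof.* In the Fréchet case, put $U_k=\{p_k\le1\}$ and $A_{j,\ell}=U_{j+1-\ell}$. Property (S1) is clear. For (S3), let $p\le Cp_k$ and take $j$ large. If $j-\ell\ge k$, the first alternative holds. Otherwise $\ell\ge2$ and $A_{j,\ell-1}\supset U_{k+1}$, so the second holds.

For (S2), put $k=j-\ell$. By (F), there are $\lambda\in D$ and $x\in U_k$ with $|\lambda|_{k+1}\le1$ and $\lambda(x)$ arbitrarily large. Put $\mu=\lambda(1-Q)$ and $e=(1-Q)x$. Since $Q(U_0)$ is bounded, the quantities $|\mu|_{k+1}$, $p_k(e)$ and $|\mu(e)-\lambda(x)|$ are bounded independently of $\lambda$ and $x$. Now divide both $\mu$ and $e$ by $\sqrt{\mu(e)}$.

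In the Silva case, choose an increasing fundamental sequence of absolutely convex compact sets $B_k$, such that $B_k$ is compact in the Banach space $E_{k+1}$ spanned by $B_{k+1}$. We may assume that $E_1$ is infinite-dimensional. Put $A_{j,\ell}=B_\ell$. Property (S1) is clear. If $B\subset B_k$, then the first alternative of (S3) holds for $\ell\le k$ and large $j$, and the second holds for $\ell>k$.

For (S2), the set $S=\varepsilon^{-1}B_\ell+\operatorname{im}Q$ is closed and absolutely convex in $E$. Its intersection with $\varepsilon B_{\ell+1}$ is relatively compact in $E_{\ell+1}$. Since $\ker Q\cap E_{\ell+1}$ is infinite-dimensional, some $e\in\ker Q\cap\varepsilon B_{\ell+1}$ lies outside $S$. By Hahn–Banach there is $\mu\in E'$ with $\mu(e)=1$ and $|\mu|\le1$ on $S$. ∎

**Lemma 4.2.** *A reflexive non-normable Fréchet space with a continuous norm satisfies (F), with $p_0$ a norm and $D$ the space of all $p_0$-continuous functionals.*

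*Proof.* Take increasing norms $q_k$ defining the topology, with dual Banach spaces $E_k'$. It suffices to find $k$ such that the dual norms of the $q_m$, restricted to $E'_k$, are not eventually all equivalent. We then take $p_0=q_k$ and pass to a subsequence.

Suppose there is no such $k$. Then the closure $F_k$ of $E_k'$ in $E_m'$ is a Banach space independent of large $m$. Each $F_k$ is a closed subspace of $F_{k+1}$, and $E'=\bigcup F_k$.

If $F_0\ne E'$, repeated use of Hahn–Banach gives a nonzero linear form on $E'$ that vanishes on $F_0$ and is continuous on each $F_k$. This form is bounded on bounded sets. The strong dual of a reflexive Fréchet space is bornological [MV, §25], so the form is evaluation at a nonzero vector of $E$. This is impossible, because $E_0'$ separates points.

Hence $E'=F_0\subset E'_m$ for some $m$. The unit ball of $q_m$ is then weakly bounded, so $E$ is normable, a contradiction. ∎

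### 4.2. The construction

**Proposition 4.3.** *Let $E$ have a scale, and let $\lambda_1,\lambda_2,\ldots\in D$ with $\lambda_1\ne0$. There is a smooth abelian group law on $E$, with identity $0$, such that every continuous one-parameter subgroup lies in $\bigcap_i\ker\lambda_i$. This group has a continuous homomorphism to $\mathbb R$ that is not smooth.*

The building block is the following. Let $W$ be a finite-dimensional vector space, and let $\varphi$ be a diffeomorphism of $W$ fixing $0$. Pull addition back by $\varphi$, and write $\ominus$ and $N\cdot a$ for differences and multiples in the resulting group.

Given a smooth map $F:W\to\mathbb R^d$ with $F(0)=0$, the *extension by $F$* is the space $W\times\mathbb R^d$ with the diffeomorphism $(w,z)\mapsto(\varphi(w),z+F(w))$. Its group law is
$$\begin{gathered}(w,z)\ominus(w',z')=\big(w\ominus w',\,z-z'+c(w,w')\big),\\ c(w,w')=F(w)-F(w')-F(w\ominus w').\end{gathered}\tag{4.1}$$
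Both $(w,z)\mapsto w$ and $(w,z)\mapsto z+F(w)$ are homomorphisms.

For $X\subset W$, let $[X]_m$ be the set of signed sums, in the group, of at most $m$ elements of $X$.

*Proof of Proposition 4.3.* At each step we have a finite biorthogonal system with functionals in $D$, its projection $Q$, and a group law as above on $W=\operatorname{im}Q$. Together with ordinary addition on $\ker Q$, this defines a group law on $E$. We start with $Q=0$ and proceed in stages $j=1,2,\dots$.

**Beginning of stage $j$.** If $\lambda_j\ne\lambda_jQ$, enlarge the system by the functional $\lambda_j(1-Q)$ and a vector of $\ker Q$ on which it equals $1$. Extend by $F=0$. This does not change the group law on $E$, and from now on $\lambda_i=\lambda_iQ$ for $i\le j$.

In stage 1 this step produces a vector $e_*$ with $\lambda_1(e_*)=1$. The functional $\lambda_1$ is a homomorphism for all subsequent laws.

Put $N=2^j+1$ and $T=jA_{j,j}$. Call a compact set $X$ *$m$-thin* if
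$$a\in[X]_m\ \text{ and }\ N\cdot a\in[X]_m\quad\Longrightarrow\quad\max_{i\le j}|\lambda_i(N\cdot a)|<1/j .$$
On an extension, $\lambda_i(w,z)$ means $\lambda_i(w)$.

Fix a smooth odd nondecreasing function $\sigma$ with $|\sigma|\le2$ and $\sigma(t)=t$ on $[-1,1]$. Put $\sigma_\ell(t)=6^{\ell-1}\sigma(6^{1-\ell}t)$.

The stage has $j$ further steps. After step $\ell$ we shall have a compact $2^{j-\ell}$-thin set $X_\ell\ni0$ in the current space $W$. We shall also have a smooth homomorphism $\chi_\ell:W\to\mathbb R$ with $|\chi_\ell|\le6^\ell$ on $X_\ell$. Start with $X_0=\{0\}$ and $\chi_0=12^j\lambda_1$.

**Step $\ell$: the extension.** Put $X=X_{\ell-1}$ and $m=2^{j-\ell+1}$, so that $m<N$. Choose a smooth function $g$ on $W$ whose zero set is $X$. Let the components of $F:W\to\mathbb R^d$ be
$$F^0=\sigma_\ell\circ\chi_{\ell-1}-\chi_{\ell-1}$$
and the products of $g$ with all monomials of degree at most $2m$. Then $F$ vanishes on $X$. By polynomial interpolation, its values at any $2m$ or fewer distinct points outside $X$ are linearly independent.

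Extend by $F$. The set $C=\overline{Q(T)}$ is compact by (S1).

*Claim: $C\times\{0\}$ is $m$-thin.* Write $a$ and $N\cdot a$ as signed sums of at most $m$ points $(w,0)$. Let $n(w)$ and $n'(w)$ be the total signed multiplicities of $w$ in the two sums. Applying the homomorphism $z+F(w)$ gives
$$\sum_w\big(Nn(w)-n'(w)\big)F(w)=0 .$$
So $Nn(w)=n'(w)$ for $w\notin X$. Since $|n'(w)|\le m<N$, both multiplicities vanish there. The projections of $a$ and $N\cdot a$ to $W$ therefore lie in $[X]_m$. As $X$ is $m$-thin, the claim follows.

By compactness, $Y_\ell=C\times[-\delta,\delta]^d$ is still $m$-thin for some $\delta\in(0,1]$. Hence $X_\ell=[Y_\ell]_2$ is $(m/2)$-thin. Put
$$\chi_\ell(w,z)=\chi_{\ell-1}(w)+z^0+F^0(w)=z^0+\sigma_\ell(\chi_{\ell-1}(w)).$$
This is a homomorphism. It is bounded by $3\cdot6^{\ell-1}$ on $Y_\ell$, and hence by $6^\ell$ on $X_\ell$.

**Step $\ell$: the embedding in $E$.** Apply (S2) $d$ times. This enlarges the biorthogonal system by pairs $(e_r,\mu_r)$ with $e_r\in\varepsilon A_{j,\ell+1}$ and $|\mu_r|\le\varepsilon$ on $A_{j,\ell}$. Identify $\mathbb R^d$ with the span of the $e_r$, and call the new projection $Q'$. By (4.1), the subtraction on $E$ changes by the term
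$$b_{j,\ell}(x,y)=\sum_r c_r(Qx,Qy)\,e_r .$$
The map $c$, the bounded set $Q(T)$ and the number $\delta$ were fixed before $\varepsilon$. So we can choose $\varepsilon$ small enough to ensure the following.

- **(a)** $Q'(jA_{j,\ell})\subset Y_\ell$.
- **(b)** The derivatives of $b_{j,\ell}$ of orders $0,\dots,j$, with base point and directions in $T\times T$, lie in $2^{-j}A_{j,\ell+1}$.

If $\ell\ge2$, then $F$ vanishes on $[Y_{\ell-1}]_2$, so $c$ vanishes on $Y_{\ell-1}\times Y_{\ell-1}$. Property (a) for the preceding step therefore gives:

- **(c)** For $\ell\ge2$, the map $b_{j,\ell}$ vanishes on $jA_{j,\ell-1}\times jA_{j,\ell-1}$.

This completes the step.

**The limit is a Lie group.** Define
$$x\ominus y=x-y+\sum_{j\ge1}\sum_{\ell=1}^jb_{j,\ell}(x,y).$$
Let $B$ be bounded and absolutely convex, let $p$ be a continuous seminorm, and fix an order of differentiation. Take base points and directions in $B\times B$, and apply (S3) to $2B$ and $p$.

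For large $j$, the derivative of each $b_{j,\ell}$ either has seminorm at most $j2^{-j}$, by (b), or is zero, by (c). Since $\sum j^22^{-j}<\infty$, the series and all its termwise derivatives converge uniformly on bounded sets. So all iterated directional derivatives of $\ominus$ exist. They are continuous on compact sets, hence continuous.

Let $\ominus_n$ be the subtraction after stage $n$. If $x_n\to x$ and $y_n\to y$, then $x_n\ominus_ny_n\to x\ominus y$. Thus the identities defining an abelian group pass to the limit, and we obtain a Lie group $G$. Each projection $Q$ in the construction is a homomorphism from $G$ to the corresponding $W$, because all later terms lie in $\ker Q$.

**One-parameter subgroups.** Let $Q_j$ be the projection at the end of stage $j$, and let $\alpha:\mathbb R\to G$ be a continuous homomorphism. For large $j$, the compact set $\alpha([0,1])$ lies in $jA_{j,j}$. By (a), both $a=Q_j\alpha(1/N)$ and $N\cdot a=Q_j\alpha(1)$ lie in the 2-thin set $Y_j$ of stage $j$. Hence $|\lambda_i(\alpha(1))|<1/j$ for $i\le j$.

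Letting $j\to\infty$ gives $\lambda_i(\alpha(1))=0$ for all $i$. Rescaling the parameter gives the same conclusion for every $\alpha(t)$.

**A non-smooth character.** Let $\chi^{(j)}=\chi_j\circ Q_j$, where $\chi_j$ is the last homomorphism of stage $j$. By (a), $|\chi^{(j)}|\le6^j$ on $jA_{j,j}$. So $\chi=\sum_j12^{-j}\chi^{(j)}$ converges uniformly on bounded sets and is a continuous homomorphism $G\to\mathbb R$.

On the line $\mathbb Re_*$ all the coordinates $z$ vanish, and $\sigma_\ell\circ\sigma=\sigma$ for $\ell\ge2$. Therefore
$$\chi(te_*)=\sum_j12^{-j}\sigma(12^jt).$$
For $t>0$, the quotient $\chi(te_*)/t$ is at least the number of $j$ with $12^jt\le1$. This tends to infinity as $t\downarrow0$, so $\chi$ is not smooth. ∎

### 4.3. Proofs of Theorem C and the Corollary

*Proof of Theorem C.* In the first two cases, Lemmas 4.1 and 4.2 provide a scale. The space $D$ contains a sequence separating points. In the first case this holds because $(E,p_0)$ is a separable normed space. In the second it holds because $E$ is a countable union of compact metrizable sets. Apply Proposition 4.3 to such a sequence.

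For $\omega$, first apply Proposition 4.3 to the space $s$ of rapidly decreasing sequences, with $p_k(x)=\sup_i(i+1)^k|x_i|$. Take the $\lambda_j$ to be the coordinates and $D$ to be their span, so that (F) holds. Since $\lambda_j(x\ominus y)=\lambda_j(Q_jx\ominus Q_jy)$, each coordinate of the group law is a smooth function of finitely many coordinates.

Choose odd increasing diffeomorphisms $\rho_i$ of $\mathbb R$ with $\rho_i((i+1)^{-k})=1/k$ for $1\le k\le i$. For $i\ge k$,
$$|x_i|\le(i+1)^{-k}\iff|\rho_i(x_i)|\le1/k .$$
A sequence of points converges in $s$, respectively in $c_0$, exactly when it converges coordinatewise and, for each $k$, all its terms satisfy the corresponding inequality beyond a common index. So $(x_i)\mapsto(\rho_i(x_i))$ is a homeomorphism $s\to c_0$.

Transport the group law by this homeomorphism. By (P1), the transported law is smooth on $\mathfrak c$, and so is the image of the curve $t\mapsto te_*$. Both conclusions therefore carry over to the manifold $\mathfrak c\cong\omega$. ∎

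*Proof of the Corollary.* Banach–Lie groups are regular, and regular groups have exponential functions [M2]. Conversely, let $E$ be non-normable.

- If $E$ is a Fréchet space without a continuous norm, then $E\cong F\times\omega$ for some Fréchet space $F$ [BP]. The group $F\times\mathfrak c$ has no exponential function.
- If $E$ is a reflexive Fréchet space with a continuous norm, or a Silva space of uncountable dimension, apply Proposition 4.3. Vectors outside $\ker\lambda_1$ generate no one-parameter subgroup.
- The only remaining Silva space is $\mathbb R^{(\mathbb N)}$, which carries the non-regular group of [HS, Theorem 1.1]. ∎

## 5. A holomorphic example

We now use polynomial maps $F$. The new difficulty is that sums of algebraic sets need not be closed.

Let $W$ be a finite-dimensional complex vector space with ordinary addition. Let $X\ni0$ be an algebraic subset, with ideal $I$. Write $\langle X\rangle_m$ for the closure of $[X]_m$. Since $[X]_m$ is constructible, its Euclidean and Zariski closures agree. Note that elements of $I$ take arbitrary prescribed values on any finite subset of $W\setminus X$.

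We use Hörmander's inequality [Hö]: if a real polynomial $P$ on $\mathbb R^n$ has a nonempty zero set $Z$, then there are $c,\alpha,\beta>0$ with
$$|P(x)|\ge c\,\operatorname{dist}(x,Z)^{\alpha}(1+|x|)^{-\beta}\quad\text{for all }x.$$

**Lemma 5.1.** *Let $w_1^\nu,\dots,w_r^\nu$ be sequences in $W$, each tending to infinity, and let $\epsilon_i=\pm1$. Suppose that $\Lambda^\nu(f)=\sum_i\epsilon_if(w_i^\nu)$ is bounded for each $f\in I$. Then, along a subsequence, $\Lambda^\nu(f)\to0$ for all $f\in I$, and $\operatorname{dist}(\sum_i\epsilon_iw_i^\nu,[X]_r)\to0$.*

*Proof.* We use induction on $r$, the case $r=0$ being trivial, and we omit $\nu$. Put $M=\max|w_i|$. Pass to a subsequence along which all $w_i/|w_i|$ and $\log|w_i|/\log M$ converge. Let $J\ne\emptyset$ be the set of indices for which the latter limit is positive, and let $\Lambda_J$ be the corresponding part of $\Lambda$.

Choose a linear form $u$ that is nonzero on the limit directions. There is $\eta>0$ such that eventually $|u(w_i)|\ge M^{2\eta}$ for $i\in J$. The polynomial
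$$q(\tau)=1-\prod_{i\in J}\big(1-\tau/u(w_i)\big)$$
has coefficients $O(M^{-2\eta})$.

Fix $f\in I$ and $k\ge1$. Each $\Lambda(fu^s)$ is bounded, so $\Lambda(f\,q(u)^k)=O(M^{-2k\eta})$. For $i\in J$ we have $q(u(w_i))=1$. For $i\notin J$ we have $|w_i|=M^{o(1)}$, so $f(w_i)q(u(w_i))^k=O(M^{-k\eta})$. Hence
$$\Lambda_J(f)=O(M^{-k\eta})\quad\text{for all }f\in I\text{ and all }k.$$

Let $Z\subset W^J$ be defined by the equations $\sum_{i\in J}\epsilon_if(w_i)=0$, $f\in I$. It contains $0$, and finitely many of these equations define it. Hörmander's inequality, applied to the sum of their squared moduli, gives $\operatorname{dist}((w_i)_{i\in J},Z)\to0$.

At a point of $Z$, the entries outside $X$ cancel, so the signed sum of the entries lies in $[X]_{|J|}$. This proves both conclusions for the indices in $J$. The induction hypothesis applies to the remaining indices. ∎

Fix a linear map $\pi:W\to V$ to a finite-dimensional space, and an integer $N$. In this section, call $X$ *$m$-thin* if $a,Na\in\langle X\rangle_m$ implies $\pi(a)=0$. On $W\times\mathbb C^d$, use the map $(w,z)\mapsto\pi(w)$.

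**Lemma 5.2.** *If $X$ is $m$-thin and $m<N$, there is a map $F:W\to\mathbb C^d$ with components in $I$ whose graph is $m$-thin.*

*Proof.* Let $f_1,f_2,\dots$ span $I$ over $\mathbb C$, and put $S_d=\langle\operatorname{graph}(f_1,\dots,f_d)\rangle_m$. Projection maps $S_{d+1}$ into $S_d$. Suppose that no $d$ works.

Consider the following polynomial conditions on $a\in W$, $\xi\in V^*$ and $\zeta\in\mathbb C^{\mathbb N}$:
$$\xi(\pi a)=1,\qquad(a,\zeta_1,\dots,\zeta_d)\in S_d,\qquad N(a,\zeta_1,\dots,\zeta_d)\in S_d\qquad(d\ge1).$$
Every finite subsystem is solvable, so the equations lie in a maximal ideal of a polynomial ring in countably many variables. The residue field has countable dimension over $\mathbb C$, and therefore equals $\mathbb C$. So the whole system has a solution.

By a diagonal argument, $(a,\zeta)$ is a coordinatewise limit of signed sums of at most $m$ points $(w,(f_s(w))_s)$. Pass to a subsequence in which the number of points and their signs are fixed, and each point $w$ either converges or tends to infinity. Lemma 5.1, applied to the divergent points, gives
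$$a=\sum_{i\le r}\epsilon_iw_i+b,\qquad b\in\langle X\rangle_{m-r},\qquad\zeta_s=\sum_{i\le r}\epsilon_if_s(w_i),$$
where $w_1,\dots,w_r$ are the limits of the convergent points. There is a similar representation of $N(a,\zeta)$.

At each point outside $X$, the signed multiplicities $n,n'$ in the two representations satisfy $Nn=n'$ and $|n'|\le m<N$. So both vanish. Hence $a,Na\in\langle X\rangle_m$, and $\pi(a)=0$. This contradicts $\xi(\pi a)=1$. ∎

*Proof of Theorem D.* Start with $W=\mathbb C$, called block $0$. In stage $j$, let $V$ be the space constructed so far, let $\pi$ be the projection to it, and put $N_j=2^j+1$ and $X_0=\{0\}$.

For $\ell=1,\dots,j$, apply Lemma 5.2 to $X_{\ell-1}$ in the additive coordinates $\varphi$, with $m=2^{j-\ell+1}$. Extend by $F\circ\varphi$ as in (4.1), and call the new coordinates block $(j,\ell)$. In additive coordinates, $W\times\{0\}$ is the graph of $F$, so it is $m$-thin. Put $X_\ell=\langle W\times\{0\}\rangle_2$, which is $(m/2)$-thin. All the maps $\varphi$ are polynomial automorphisms.

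We obtain an abelian group law on the product of all blocks, with two properties.

- **(i)** $(x\ominus y)_{j,\ell}=x_{j,\ell}-y_{j,\ell}+c_{j,\ell}(x,y)$, where $c_{j,\ell}$ is a polynomial in the earlier blocks. For $\ell\ge2$, it vanishes when $x_{j,\ell-1}=y_{j,\ell-1}=0$.
- **(ii)** If block $(j,j)$ vanishes in both $a$ and $N_j\cdot a$, then all blocks of $N_j\cdot a$ preceding stage $j$ vanish.

*Choice of weights.* Use the maximum norm on each block. Let $D_j$ be $2^j$ times the total dimension of the blocks of stage $j$. Put $\varepsilon_0=1$, and choose numbers $0<\varepsilon_{j,\ell}\le D_j^{-j}$ successively so that
$$\varepsilon_{j,\ell}D_j^j\,|c_{j,\ell}(x,y)|\le2^{-j}\tag{5.1}$$
whenever all earlier blocks $\beta$ satisfy $\varepsilon_\beta|x_\beta|\le j$ and $\varepsilon_\beta|y_\beta|\le j$.

Let $T_j=\{x:\varepsilon_\beta|x_\beta|\le j\text{ for all }\beta\}$. By (i), there is $L_j$ such that
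$$|c_{j,\ell}(x,y)|\le L_j\max(|x_{j,\ell-1}|,|y_{j,\ell-1}|)\qquad(x,y\in T_j,\ \ell\ge2).\tag{5.2}$$
By (ii) and compactness, we can choose $R_j\ge\max(D_j,\,j2^jL_j)$ so large that the following holds.

- **(iii)** If $a$ and $N_j\cdot a$ lie in $T_j$, and their blocks $(j,j)$ have norm at most $j/R_j$, then all blocks of $N_j\cdot a$ preceding stage $j$ have norm less than $1/j$.

For $k\ge0$, define $\gamma_k(0)=1$ and
$$\gamma_k(j,\ell)=\begin{cases}\varepsilon_{j,\ell}D_j^k,&k\le j-\ell,\\ R_j^k,&k>j-\ell.\end{cases}$$
Let $E$ be the Fréchet space of all $x$ such that $p_k(x)=\sup_\beta\gamma_k(\beta)|x_\beta|$ is finite for every $k$. On stage $j$ we have $\gamma_k/\gamma_{k+1}\le1/D_j$. These ratios are therefore summable over all scalar coordinates, and $E$ is nuclear by the Grothendieck–Pietsch criterion [MV, §28].

*The group law is holomorphic on $E$.* Suppose that $j>k$ and $p_{k+1}(x),p_{k+1}(y)\le j$. Then $x,y\in T_j$, and we claim that
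$$\gamma_k(j,\ell)\,|c_{j,\ell}(x,y)|\le2^{-j}.$$
If $k\le j-\ell$, this follows from (5.1). Otherwise $\ell\ge2$ and $\gamma_{k+1}(j,\ell-1)=R_j^{k+1}$. By (5.2), the left side is then at most $jL_j/R_j\le2^{-j}$.

So the series $\sum c_{j,\ell}$ of continuous polynomials converges in $p_k$, uniformly on every $p_{k+1}$-ball. Its sum is continuous and holomorphic on complex lines, hence holomorphic. Therefore $E$ is a subgroup of the product, and is a complex Lie group.

*One-parameter subgroups.* Let $\alpha:\mathbb R\to E$ be a continuous homomorphism for this law. For large $j$, we have $p_1\le j$ on $\alpha([0,1])$. Since $\gamma_1(j,j)=R_j$, property (iii) applies to $a=\alpha(1/N_j)$. Letting $j\to\infty$ gives $\alpha(1)=0$. Rescaling the parameter shows that $\alpha$ is trivial. ∎
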